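\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amscd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ind}{\operatorname{ind}}

\title{Hirzebruch classes and $L$-classes\\ for complex analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hirzebruch class at $y=1$ of a polarized Hodge module equals the $L$-class of its underlying self-dual complex, on every complex manifold, compact or not, and on every compact complex space. No algebraic structure or K\"ahler metric is assumed.

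In particular, the Goresky--MacPherson $L$-class of a compact complex space of pure dimension is its intersection Hirzebruch class at $y=1$. In degree zero this is a Hodge index theorem for intersection cohomology groups which need not carry a Hodge structure.

For compact algebraic varieties the equality was conjectured by Brasselet, Sch\"urmann and Yokura and recently proved by Tan. Our proof does not use that theorem. It combines a signature theorem for indefinite flat bundles with non-resonant singularities and a reduction to the non-resonant case on a $\PP^1$-bundle.
\end{abstract}

\section*{Introduction}

The signature of a compact complex manifold is $\sum(-1)^qh^{p,q}$. For K\"ahler manifolds this is the Hodge index theorem. By the Atiyah--Singer theorem \cite{AS} it remains true when there is no Hodge decomposition. We prove the corresponding statement for singular spaces, as an identity of characteristic classes and with coefficients in any polarized Hodge module.

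Let $M$ be a polarized real Hodge module on a complex space $X$ in the sense of M.~Saito \cite{S1,S2}, with underlying perverse sheaf $K$. The polarization makes $K$ self-dual, and the Hodge filtration gives the class of coherent sheaves
\[
MHC_y(M):=\sum_p\,[gr^F_{-p}DR(M)]\,(-y)^p .
\]
Suppose first that $X$ is a manifold. With $ch_{(2)}:=\sum 2^i\,ch^i$ and $\lambda_1:=\sum\Lambda^i$, put
\begin{equation}\label{t}
t(M):=\frac{ch_{(2)}(MHC_1(M))}{ch_{(2)}(\lambda_1T^*X)}\in H^*(X,\Q).
\end{equation}
Let $g:W\to X$ be a $C^\infty$-map from a closed oriented manifold, transversal to a Whitney stratification adapted to $K$. Then the middle cohomology of $g^*K$ has a signature $\sign(W;M)$. The sign conventions are fixed in Sections 1 and 2.

\begin{thm}\label{A}
Let $X$ be any complex manifold and $M$ a polarized Hodge module on $X$. For every such map $g:W\to X$,
\[
\sign(W;M)=\int_W L^*(TW)\cdot g^*t(M).
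\]
\end{thm}

For a compact complex space $X$, possibly singular, we have the {\em $L$-class transformation} $L_*$ of Cappell--Shaneson \cite{CS} on the cobordism group $\Omega(X)$ of self-dual complexes. We also have Levy's {\em Todd transformation} $td_*$ \cite{Le}, and with it the {\em Hirzebruch class}
\[
T_{1*}(M):=td_{(2)}(MHC_1(M)),\qquad td_{(2)}:=\sum_k2^{-k}\,td_k .
\]

\begin{thm}\label{B}
For every compact complex space $X$ the following diagram commutes:
\[
\begin{CD}
\{\text{polarized Hodge modules on }X\} @>>> \Omega(X)\\
@V MHC_1 VV @VV L_* V\\
G_0(X) @> td_{(2)} >> H_{2*}(X,\Q).
\end{CD}
\]
\end{thm}

For $X$ of pure dimension $n$, let $IC^H_X$ be the intersection cohomology Hodge module. Put $IT_{1*}(X):=(-1)^nT_{1*}(IC^H_X)$ and $I\Omega^p_X:=gr^F_{-p}DR(IC^H_X)[p-n]$.

\begin{cor}\label{C}
For every compact complex space $X$ of pure dimension, $IT_{1*}(X)$ is the Goresky--MacPherson class $L_*(X)$. In particular:
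\begin{enumerate}
\item The intersection cohomology signature of $X$ is
\[
\sign(X)=\sum_{p,q}(-1)^q\dim H^q(X,I\Omega^p_X).
\]
\item $L_*(X)$ lies in the image of $td_{(2)}:G_0(X)\to H_{2*}(X,\Q)$.
\end{enumerate}
\end{cor}

For algebraic $X$, the equality $IT_{1*}(X)=L_*(X)$ was proposed by Brasselet, Sch\"urmann and Yokura \cite[Sec.~5]{BSY}, following an announcement of Cappell and Shaneson. Its degree zero part for projective $X$ is due to Saito \cite{S1}. Rational homology manifolds were treated by Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{FP,FPS}, and further classes of varieties in \cite{BSW,AMS}. Tan \cite{Tan} then proved Theorem \ref{B} for algebraic Hodge modules on all compact algebraic varieties. For a variation of Hodge structure without singularities, Theorem \ref{A} is the formula of Atiyah, Meyer and Lusztig \cite{At,Me,Lu}. For flat bundles on surfaces with boundary, compare \cite{KPW}.

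\begin{rem}
We claim no priority for the algebraic case. What is new is the removal of all algebraicity and K\"ahler assumptions, the removal of compactness in Theorem \ref{A}, and the proof. We work with rational homology and do not treat the $K$-theoretic refinement of the conjecture.
\end{rem}

Tan computes both classes for the intersection complex along a normal crossing divisor. We avoid this computation by three steps.
\begin{itemize}
\item Call a variation {\em non-resonant} if no local monodromy has the eigenvalue $1$. On a branched cover of $W$, its de Rham operator is then a small perturbation of an elliptic operator on a closed manifold. The perturbation is controlled by a Hardy inequality, and the $G$-index theorem applies (Section 3).
\item Twisting by a small power of a function changes both classes by the same vanishing cycle term (Section 4).
\item On the bundle $\PP(\OO\oplus\OO(D))$ a divisor $D$ becomes part of a principal divisor, even if $X$ has no meromorphic functions. So every variation can be made non-resonant there. This raises the dimension, and we therefore use induction on the cohomological degree (Section 5).
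\end{itemize}
Transversal test manifolds, root orbifolds, truncated logarithmic heights and a Kodaira fibration also occur in \cite{Tan}. Varying an exponent to compare signatures with Hodge filtrations is an idea from representation theory \cite{BB,ALTV,SV}. Our way of making unipotent monodromy small is related to Deligne's patching construction in \cite{IS}.

\medskip\noindent{\em Conventions.} Homology and cohomology of spaces have rational coefficients. A cohomology class vanishes if it does so on every relatively compact open set, so we freely shrink a manifold around a compact subset. In particular, Chern characters of coherent sheaves are defined as in \cite{AH}, and resolutions consist of finitely many blow-ups. We identify $\R(1)$ with $\R$ by $2\pi i\mapsto1$.

\section{$L$-classes and transversal maps}

A {\em self-dual complex} on a complex space $X$ is a bounded constructible complex $K$ of real sheaves with a perfect symmetric or skew-symmetric pairing $S:K\otimes K\to\omega_X$ into the dualizing complex. For cobordism of such complexes see \cite{You} and \cite[Sec.~4]{BSY}. We use that $K$ is cobordant to its perverse cohomology ${}^p\mathcal H^0K$, and that a perverse $K$ is cobordant to $I^\perp/I$ for any isotropic subobject $I$.

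Let $X$ be a complex manifold of dimension $n$. A {\em test map} is a smooth map $g:W\to X$ from a closed oriented manifold, transversal to a Whitney stratification adapted to $K$. Then $g^*K$ is self-dual up to a shift \cite[Sec.~5.4]{KS}. If $\dim W=2n-2k$, we get a nondegenerate form on $H^{-k}(W,g^*K)$. Let $\sigma(W;K)$ be its signature. We put $\sigma(W;K)=0$ if the form is skew-symmetric or $\dim W$ is odd.

\begin{lem}\label{ell}
There is a unique class $\ell(K)\in H^*(X)$ with
\[
\sigma(W;K)=\int_WL^*(TW)\cdot g^*\ell(K)
\]
for all test maps. It is additive and depends only on the cobordism class of $K$. For a proper holomorphic map $h:X'\to X$ of manifolds,
\[
h_*\bigl(L^*(TX')\,\ell(K')\bigr)=L^*(TX)\,\ell(Rh_*K').
\]
\end{lem}

\begin{proof}
Maps and bordisms can be made transversal, and by Lefschetz duality the signature of a boundary vanishes. So $\sigma$ is a homomorphism on $\Omega^{SO}_*(X)$. By the K\"unneth formula, $\sigma(W\times W';K)=\sigma(W;K)\sign(W')$. By Thom's theorem, $[W,g]\mapsto g_*(L^*(TW)\cap[W])$ induces an isomorphism
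\[
\Omega^{SO}_*(X)\otimes_{\Omega^{SO}_*}\Q\simeq H_*(X),
\]
where $\Omega^{SO}_*$ acts on $\Q$ by the signature. This defines $\ell(K)$. Additivity and cobordism invariance hold for each $\sigma(W;K)$.

For the last claim, stratify $h$ and take $g$ transversal to the strata of $X$. Then $W':=W\times_XX'\to X'$ is a test map, and $TW'=TW+TX'-TX$ stably. Proper base change gives $\sigma(W';K')=\sigma(W;Rh_*K')$, which is the required formula evaluated on $g$.
\end{proof}

For a compact complex space, $L_*(K)\in H_{2*}(X)$ is defined by the same signatures, taken on transversal fibers of stable maps to spheres. It is a cobordism invariant and commutes with pushdown \cite{CS}, \cite[Sec.~4]{BSY}. For compact smooth $X$ it follows that
\begin{equation}\label{Lsm}
L_*(K)=L^*(TX)\,\ell(K)\cap[X].
\end{equation}

\section{Hirzebruch classes of polarized Hodge modules}

We list the properties of Saito's theory that are needed. They hold in the analytic context and with real coefficients. Let $M$ be a polarized Hodge module of weight $w$, with underlying self-dual complex $(K,S)$.

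\begin{enumerate}
\item[MH1:] $M$ is an orthogonal sum of modules with strict support. Those with strict support $Z$ correspond to polarized variations of weight $w-\dim Z$ on smooth dense Zariski open subsets of $Z$, with quasi-unipotent local monodromy \cite[Thm.~3.21]{S2}.

\item[MH2:] Let $h$ be a projective morphism with relatively ample class $\eta$. Then hard Lefschetz holds for the modules $\mathcal H^ih_*M$. The primitive part $P^{-i}\subset\mathcal H^{-i}h_*M$ has weight $w-i$ and is polarized by $(-1)^{i(i-1)/2}S(\cdot,\eta^i\cdot)$ \cite[Thm.~5.3.1]{S1}.

\item[MH3:] For a holomorphic function $f$, let $\psi$ and $\phi$ be the perverse unipotent nearby and vanishing cycle functors. There is an induced pairing $\phi S$, for which the logarithm $N$ of the monodromy is skew. The primitive part $P_i\subset gr_{w+i}\,\phi M$ for the monodromy filtration has weight $w+i$ and is polarized by $\phi S(\cdot,N^i\cdot)$ \cite[Sec.~5.2]{S1}.

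The construction of $\phi S$ is purely sheaf theoretic. It makes $\phi$ a duality preserving exact functor which is the identity on complexes supported in $\{f=0\}$. It commutes with proper direct images, and with inverse images under maps transversal to a Thom stratification of $f$.

\item[MH4:] $MHC_y$ is additive on mixed Hodge modules and commutes with projective pushdown \cite[Sec.~2.3]{S1}. One has $MHC_y(M(-1))=-y\,MHC_y(M)$. Let $M(!H)$ and $M(*H)$ be the two extensions of $M$ across $H=\{f=0\}$. In the Grothendieck group \cite[Sec.~2]{S2},
\[
[M(!H)]=[M]+[\psi M]-[\phi M],\qquad [M(*H)]=[M]+[\psi M(-1)]-[\phi M].
\]

\item[MH5:] (a) Let $H=\{t=0\}$ be a smooth divisor. Index the $V$-filtration of the left $D$-module $\mathcal M$ so that $t\partial_t-\alpha$ is nilpotent on $gr_V^\alpha$. For $\alpha>-1$, a section of $V^\alpha\mathcal M$ lies in $F_p$ if it does so off $H$. The filtered de Rham complexes of $M(*H)$ and $M(!H)$ are filtered quasi-isomorphic to the logarithmic de Rham complexes of $V^0\mathcal M$ and $V^{>0}\mathcal M$, respectively \cite[Sec.~3.2]{S1}, \cite{Wei}.

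(b) Let $V$ be a variation as in MH1 on the complement of a normal crossing divisor $D$ in an $n$-dimensional manifold, with open inclusion $j$. Let $\mathcal V$ be the Deligne extension with residue eigenvalues in $[0,1)$. Then the filtered de Rham complex of $j_*V[n]$ is $\Omega^\bullet(\log D)\otimes\mathcal V\,[n]$ \cite[3.11]{S2}.
\end{enumerate}

Following \cite{FPS}, we attach to $M$ the self-dual complex $(K,\epsilon(w)S)$, where
\[
\epsilon(0)=1,\qquad\epsilon(w+2)=-\epsilon(w).
\]
The sign $\epsilon(1)$ is fixed by requiring that $\R^H_{\PP^1}[1]$ have $L$-class $-[\PP^1]$. This complex defines $\sign(W;M)$, $\ell(M)$, $L_*(M)$ and the upper arrow in Theorem \ref{B}. Theorem \ref{A} asserts that the {\em defect}
\[
\delta(M):=L^*(TX)\,\bigl(\ell(M)-t(M)\bigr)\in H^*(X)
\]
vanishes. Note that $L^*(TX)\,t(M)$ is Poincar\'e dual to $td_{(2)}MHC_1(M)$. So it commutes with projective pushdown, by MH4 and the Riemann--Roch theorem \cite{AH,Le}.

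\begin{lem}\label{lef}
\begin{enumerate}
\item Let $h:X'\to X$ be a projective morphism of manifolds, and let $c$ denote either $\ell$ or $t$. Then
\[
h_*\bigl(L^*(TX')\,c(M)\bigr)=L^*(TX)\sum_jc(P^{-2j}).
\]
For a projective morphism of compact spaces, likewise $h_*L_*(M)=\sum_jL_*(P^{-2j})$ and $h_*T_{1*}(M)=\sum_jT_{1*}(P^{-2j})$.
\item In the situation of MH3,
\[
\ell(\phi K,\epsilon(w)\phi S)=\sum_j\ell(P_{2j}),\qquad t(\phi M)=\sum_jt(P_{2j}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first part is the argument of \cite{FPS}. The complex $Rh_*K$ is cobordant to its perverse $\mathcal H^0$, which is the orthogonal sum of the $\eta^jP^{-2j}$. On such a summand the form is $(-1)^j$ times the polarization, and $(-1)^j\epsilon(w)=\epsilon(w-2j)$. On the Hodge side, $P^{-i}$ contributes to $MHC_1(h_*M)$ with the factor $(-1)^i\sum_{j=0}^i(-1)^j$. This is $1$ for even $i$ and $0$ for odd $i$.

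The monodromy filtration is self-dual, so $\phi K$ is cobordant to $gr_w\phi K=\bigoplus_jN^jP_{2j}$. Since $N$ is skew, the form on $N^jP_{2j}$ is again $(-1)^j$ times the polarization. The same count proves the second part.
\end{proof}

\section{A signature theorem for non-resonant variations}

Let $Y$ be a complex manifold of dimension $n$, and $D=\sum_{j=1}^kD_j$ a normal crossing divisor with smooth $D_j=\{s_j=0\}$. Let $V$ be a polarized variation on $Y\setminus D$ with quasi-unipotent local monodromy, and $M$ the corresponding Hodge module, of weight $w$. We call $V$ {\em non-resonant} if $1$ is not an eigenvalue of the monodromy around any $D_j$. Then $K=j_!V[n]=Rj_*V[n]$. The case $D=\emptyset$ is allowed.

\begin{prop}\label{nonres}
If $V$ is non-resonant, then $\ell(M)=t(M)$.
\end{prop}

Put $x_j:=c^1(\OO(D_j))$ and $B:=\sum_p(-1)^p[gr_F^p\mathcal V]$. By MH5(b) and the residue sequence for $\Omega^1(\log D)$,
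\begin{equation}\label{tlog}
t(M)=(-1)^n\,ch_{(2)}(B)\prod_j\frac2{1+e^{-2x_j}} .
\end{equation}
The rest of this section computes $\ell(M)$.

Choose an even $r\ge4$ such that all eigenvalues of the local monodromies are $(r/2)$-th roots of unity. Let $\rho:\mathcal Y\to Y$ be the orbifold obtained by taking $r$-th roots along the $D_j$, with $\rho^*D_j=r\DD_j$. On $\mathcal Y$ the monodromies are unipotent. Their logarithms $N_j$ are commuting flat endomorphisms defined near $\DD_j$. Let $E$ be the Deligne extension on $\mathcal Y$ with nilpotent residues. The Hodge filtration extends to subbundles of $E$ \cite{Sch}, and $\rho_*gr^p_FE=gr^p_F\mathcal V$. By the choice of $r$:
\begin{equation}\label{wts}
\text{the weights of $\mu_r$ on $E|_{\DD_j}$ lie in }\{2,4,\dots,r-2\}.
\end{equation}
Here the normal bundle of $\DD_j$ has weight $1$. Let $q$ be the flat Hermitian form given by the polarization, normalized to have the sign $(-1)^p$ on the $p$-th Hodge component.

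\begin{lem}\label{trunc}
Over a relatively compact open subset of $Y$, the flat Hermitian bundle $(V_\C,q,\nabla)$ is isomorphic to $(E,q',\nabla')$ off the divisor, where:
\begin{enumerate}
\item $q'$ is a smooth nondegenerate Hermitian form on all of $E$.
\item In each chart with $\DD_j=\{z_j=0\}$ there is a smooth frame of $E$ in which $q'$, the $N_j$ and the action of the local group are constant, and
\[
\nabla'=d-\frac1{2\pi}\sum_j N_j\,d\arg z_j .
\]
\item There is an orthogonal splitting $E=E^+\oplus E^-$ into a positive and a negative subbundle, with $[E^+]-[E^-]=\sum_p(-1)^p[gr^p_FE]$.
\end{enumerate}
\end{lem}

\begin{proof}
We use finitely many charts. Write $z_j=\exp(2\pi i(\xi_j+iy_j))$. In the Deligne frame, $\nabla=d-\sum N_j(d\xi_j+i\,dy_j)$ and
\[
q(u,v)=q_0\bigl(e^{-i\sum y_jN_j}u,\ e^{-i\sum y_jN_j}v\bigr),
\]
where $q_0$ is a constant form for which the $N_j$ are skew.

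Choose metrics on the $\OO(D_j)$ and put $\hat y_j:=-\log|s_j|/2\pi r$, so that $\hat y_j-y_j$ is smooth. Fix a smooth function $\chi\ge0$ with $\chi(s)=0$ for $s\le-1$ and $\chi(s)=s$ for $s\ge1$. For a large number $R$,
\[
\Phi:=\exp\Bigl(i\sum_j\chi(\hat y_j-R)N_j\Bigr)
\]
is a globally defined automorphism of $E$ off the divisor. Put $q':=q(\Phi\,\cdot,\Phi\,\cdot)$ and $\nabla':=\Phi^{-1}\nabla\Phi$. These are given by the formulas above with $y_j$ replaced by $y_j':=y_j-\chi(\hat y_j-R)$. This function is smooth across $\DD_j$ and invariant under the local group. That proves (1), and the change of frame $e^{i\sum y'_jN_j}$ gives (2).

For a point $z$ of the chart, let $z'$ be the point obtained by replacing each $y_j$ by $y_j'$. If $z_j=0$, choose $\xi_j$ arbitrarily. Then $q'$ at $z$ has the same matrix as $q$ at $z'$. Moreover $y_j'\le R+O(1)$ and $|z-z'|=O(e^{-2\pi R})$.

In the Deligne frame, the Hodge metric and its inverse grow at most polynomially in the $y_j$ \cite{Sch,CKS}. So the distance from $F(z)$ to $F(z')$, measured in the Hodge metric at $z'$, is $O(R^Ce^{-2\pi R})$. For large $R$ it follows that $q'$ is nondegenerate on every $F^p(z)$, and definite of sign $(-1)^p$ on $F^p\cap(F^{p+1})^\perp$. Summing these bundles over even and odd $p$ gives (3).
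\end{proof}

From now on we write $q,\nabla$ for $q',\nabla'$.

It suffices to consider test maps $g:W\to Y$ with $\dim W=2m$ for which each $g^*\OO(D_j)$ is the $r$-th power of a smooth line bundle $R_j$. Indeed, the homotopy fiber of the map $Y\to K(\mathbb Z/r,2)^k$ given by the $x_j$ has the rational homology of $Y$, hence also its rational bordism. For such $g$, put
\[
\tilde W:=\Bigl\{(x,\zeta)\in\bigoplus R_j\ \Big|\ \zeta_j^r=s_j(g(x))\text{ for all }j\Bigr\},\qquad\tilde W_j:=\{\zeta_j=0\}.
\]
By transversality $\tilde W$ is a closed oriented manifold. The group $G:=\mu_r^k$ acts on it with quotient $W$. Orbifold bundles on $\mathcal Y$ pull back to $G$-bundles on $\tilde W$, and we keep their names. After a further smooth change of frame, Lemma \ref{trunc}(2) holds on $\tilde W$ with $\zeta_j$ in place of $z_j$.

A splitting of $E$ into orthogonal positive and negative subbundles determines a positive definite metric on $E$.

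\begin{lem}\label{small}
For every $\varepsilon>0$ there is a smooth $G$-invariant splitting of $E$ over $\tilde W$ for which $|N_j|<\varepsilon$ along $\tilde W_j$, for all $j$. It is equivariantly homotopic to the splitting of Lemma \ref{trunc}.
\end{lem}

\begin{proof}
Fix a point $x$, and let $\mathfrak a$ be the non-unital algebra generated by the $N_j$ with $x\in\tilde W_j$. It is nilpotent and stable under $q$-adjoints. If $\mathfrak a^l\ne0=\mathfrak a^{l+1}$ with $l\ge1$, then $I:=\mathfrak a^lE_x$ is isotropic and killed by $\mathfrak a$. Hence also $\mathfrak aE_x\subset I^\perp$. Induction on $I^\perp/I$ gives a self-dual flag which is strictly lowered by $\mathfrak a$.

Split this flag by a self-dual grading. The corresponding one-parameter subgroup of $U(E_x,q)$ contracts $\mathfrak a$ to $0$ under conjugation. So a splitting with the required bound exists at $x$, and hence near $x$.

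The splittings of a fiber form a symmetric space of nonpositive curvature. The squared Hilbert--Schmidt norm $|N_j|^2$ is a convex function on it, because along a geodesic it is a sum of real exponentials with nonnegative coefficients. So we can glue a $G$-stable finite family of local splittings by taking centers of mass with respect to a partition of unity. Geodesics give the homotopy.
\end{proof}

For a $G$-bundle $E'$ on $\tilde W$, let $\ind(E')$ be the multiplicity of the trivial representation in the index of the signature operator twisted by $E'$.

\begin{lem}\label{index}
$\sigma(W;K)=\pm\bigl(\ind(E^+)-\ind(E^-)\bigr)$, with a sign depending only on $n$ and $w$.
\end{lem}

\begin{proof}
Fix an invariant Riemannian metric on $\tilde W$ and metrics on the $R_j$. Then choose the splitting by Lemma \ref{small}, and a smooth invariant connection $\nabla^0$ preserving $q$ and the splitting. Below, $c$ denotes constants independent of $\varepsilon$, while $C$ may depend on $\varepsilon$.

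Let $\mathcal H^0$ be the space of $G$-invariant $L^2$-sections of $\Lambda^*T^*\tilde W\otimes E$, and $\mathcal H^1$ the corresponding first Sobolev space. Put $U:=\tilde W\setminus\bigcup\tilde W_j$, and
\[
\mathsf D:=d_\nabla+d_\nabla^*\quad\text{on }U,\qquad\mathsf D_0:=d_{\nabla^0}+d_{\nabla^0}^*\quad\text{on }\tilde W.
\]
Let $\tau$ be the usual signature involution, multiplied by $\pm1$ on $E^\pm$. Both connections preserve $q$, so both operators anticommute with $\tau$, as in \cite{Lu}. By Lemma \ref{trunc}(2), their difference is a symmetric bundle endomorphism with
\begin{equation}\label{pert}
|\mathsf D-\mathsf D_0|\le c\,\varepsilon\sum_j|\zeta_j|^{-1}+C .
\end{equation}

{\em Step 1: the Hardy inequality.} Along $\tilde W_j$, the $j$-th factor $\mu_r$ acts on $\Lambda^*T^*\tilde W\otimes\C$ with weights $0,\pm1$. By (\ref{wts}) it has no invariants on the fibers of $\Lambda^*T^*\tilde W\otimes E$ there. Trivialize this bundle on the normal discs by radial parallel transport. The mean value of an invariant section over a normal circle is an invariant vector, so it is zero. Wirtinger's inequality on these circles gives
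\begin{equation}\label{hardy}
\bigl\|\,|\zeta_j|^{-1}u\,\bigr\|\le c\,\|\nabla^0u\|+C\|u\|\qquad(u\in\mathcal H^1).
\end{equation}
Cutting off near the $\tilde W_j$, we also see that the invariant smooth sections with compact support in $U$ are dense in $\mathcal H^1$.

{\em Step 2: the index.} The Weitzenb\"ock formula gives $\|\nabla^0u\|\le\|\mathsf D_0u\|+C\|u\|$. Together with (\ref{pert}) and (\ref{hardy}), this yields for small $\varepsilon$
\[
\|(\mathsf D-\mathsf D_0)u\|\le\tfrac12\|\mathsf D_0u\|+C\|u\| .
\]
By the Kato--Rellich theorem, the operators $\mathsf D_0+s(\mathsf D-\mathsf D_0)$, $0\le s\le1$, are self-adjoint with domain $\mathcal H^1$. They are essentially self-adjoint on the sections compactly supported in $U$. Since $\mathcal H^1\to\mathcal H^0$ is compact, they form a continuous family of Fredholm operators, odd with respect to $\tau$. Therefore
\begin{equation}\label{trace}
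\operatorname{tr}(\tau|\ker\mathsf D)=\ind(E^+)-\ind(E^-).
\end{equation}

{\em Step 3: the kernel.} By essential self-adjointness, the minimal and maximal closed extensions of $d_\nabla$ agree. By the Fredholm property, $\ker\mathsf D$ is the cohomology of this $L^2$-complex \cite{BL}. The invariant forms which are locally $L^2$, together with their differentials, form a complex of fine sheaves on $W$. It resolves $g^*V_\C$ on $U/G$. We claim that its stalks on $g^{-1}(D_j)$ are acyclic.

Work in a rotation invariant chart with the frame of Lemma \ref{trunc}(2), and let $v:=\partial/\partial\arg\zeta_j$. Then
\[
\mathcal L:=d_\nabla\iota_v+\iota_vd_\nabla=L_v-N_j/2\pi .
\]
By (\ref{wts}), invariant forms have no zero Fourier mode for the rotation generated by $v$. Since $N_j$ is nilpotent, $\mathcal L$ has an $L^2$-bounded inverse on invariant forms, which commutes with $d_\nabla$. So $\iota_v\mathcal L^{-1}$ is a bounded contracting homotopy. This proves the claim.

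Hence $\ker\mathsf D\simeq H^*_c(U/G,g^*V_\C)$, and the intersection pairing is given by integration. The left side of (\ref{trace}) is thus the signature of the Hermitian form $\int q(\alpha\wedge\beta)$ in degree $m$ if $m$ is even. If $m$ is odd, it is the signature of $\pm i\int q(\alpha\wedge\beta)$, with a sign independent of $m$.

Up to a power of $i$ depending on $n$, $w$ and the parity of $m$, this is the Hermitian extension of the real form defining $\sigma(W;K)$. That form is symmetric only for $m\equiv w-n\bmod 2$. For the other parity both signatures vanish. The lemma follows.
\end{proof}

\begin{lem}\label{calc}
Let $E'$ be a holomorphic orbifold bundle on $\mathcal Y$ satisfying (\ref{wts}). Then
\[
\ind(E')=\int_WL^*(TW)\cdot g^*\Bigl(ch_{(2)}(\rho_*E')\prod_j\frac2{1+e^{-2x_j}}\Bigr).
\]
\end{lem}

\begin{proof}
Put $B':=\rho_*E'$. Locally, the inclusion $\rho^*B'\subset E'$ is a direct sum of inclusions $\OO\subset\OO(\sum a_j\DD_j)$ with $2\le a_j\le r-2$. So the sheaves
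\[
E'_b:=E'\cap\rho^*B'\bigl(\textstyle\sum b_j\DD_j\bigr),\qquad1\le b_j\le r-1,
\]
are locally free. They lead from $E'$ down to $\rho^*B'(\sum\DD_j)$.

Lowering one $b_j\ge2$ by one changes the class in $K_G(\tilde W)$ by the Gysin image of a bundle $Q$ of weight $b_j$ on $\tilde W_j$. The index is compatible with embeddings \cite{AS}. So it changes by the index of the signature operator of $\tilde W_j$ twisted by $Q\otimes(1+\nu^{-1})$, where $\nu$ is the normal bundle. The $j$-th factor $\mu_r$ acts trivially on $\tilde W_j$, and on this bundle with the nonzero weights $b_j$ and $b_j-1$. So the invariant part of the index does not change, and we may take $E'=\rho^*B'(\sum\DD_j)$.

Now apply the $G$-index theorem \cite{AS}. Let $\tilde L$ be the multiplicative class of $x/\tanh(x/2)$. For $\gamma\in G$ put $I:=\{j\mid\gamma_j\ne1\}$ and $e_j:=\gamma_j^{-1}e^{-x_j/r}$. The fixed set of $\gamma$ is $\bigcap_{j\in I}\tilde W_j$. It has degree $r^{k-|I|}$ over a submanifold of $W$ dual to $\prod_{j\in I}x_j$. Stably we have $T\tilde W=TW+\sum_j(R_j-R_j^r)$. So the trace of $\gamma$ on the index is
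\[
\int_W\tilde L(TW)\,ch(B')\prod_j\tanh(x_j/2)\cdot e_j^{-1}\,\frac{1+e_j}{1-e_j},
\]
where we omit $g^*$. The mean value of $e_j^{-1}(1+e_j)/(1-e_j)$ over $\gamma_j\in\mu_r$ is $2/(1-e^{-x_j})$. Hence
\[
\ind(E')=\int_W\tilde L(TW)\,ch(B')\prod_j\frac2{1+e^{-x_j}} .
\]
Doubling all Chern roots gives the formula of the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonres}]
Apply Lemma \ref{calc} to the bundles $gr^p_FE$. With Lemmas \ref{trunc}--\ref{index} and (\ref{tlog}), we get
\[
\ell(M)=\kappa(n,w)\,t(M)
\]
for a universal sign $\kappa(n,w)$. We determine it from examples with $D=\emptyset$ and $t(M)\ne0$. A Tate twist changes the sign of both sides, so only the parity of $w$ matters.

The choice of $\epsilon$ gives $\kappa(0,0)=\kappa(1,1)=1$. Lemma \ref{lef}(1) for the constant module and $\PP^2\times\PP^n\to\PP^n$ gives $\kappa(n+2,n+2)=\kappa(n,n)$. So $\kappa(n,n)=1$ for all $n$.

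For $n\ge1$, take a smooth projective family of curves $S\to C$ over a compact curve with $\sign(S)\ne0$ \cite{At}. Apply Lemma \ref{lef}(1) to the constant module and $S\times\PP^{n-1}\to C\times\PP^{n-1}$. Only $P^0$ contributes. It is smooth of weight $n+1$, and $t(P^0)\ne0$ because $\sign(S)\ne0$. Hence $\kappa(n,n+1)=\kappa(n+1,n+1)=1$. For $n=0$ and $w$ odd, both sides vanish.
\end{proof}

\section{Twisting and vanishing cycles}

For $a\in\C^*$ and $\theta>0$, let $A$ be the orthogonal local system of rank two on $\PP^1\setminus\{0,a\}$ whose monodromy is the rotation by $2\pi\theta$ around $0$ and by $-2\pi\theta$ around $a$. Its complexification is spanned by $u^{\theta}$ and $u^{-\theta}$, where $u:=t/(t-a)$. In this section $j$ denotes the inclusion of $\PP^1\setminus\{0,a\}$ or of its inverse image. For a self-dual complex $\mathcal F$ on $\PP^1$, write $\sign(\mathcal F)$ for the signature of $H^0(\PP^1,\mathcal F)$.

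\begin{lem}\label{curve}
Let $\mathcal F$ be an $\R$-constructible self-dual complex on $\PP^1$. Suppose that its cohomology sheaves are locally constant on $\Delta\setminus\{0\}$, where $\Delta$ is an open disc around $0$ containing $a$. Then for all sufficiently small $\theta>0$,
\[
\sign\bigl(j_!(\mathcal F\otimes A)\bigr)-2\sign(\mathcal F)=-2\sign(\phi\mathcal F),
\]
where $\phi$ is taken at $t=0$.
\end{lem}

\begin{proof}
For small $\theta$ we have $j_!(\mathcal F\otimes A)=Rj_*(\mathcal F\otimes A)$, so this complex is self-dual.

Cut $\PP^1$ into two open discs $U_1\ni0,a$ and $U_2$ along a circle in $\Delta$ centered at $0$. By duality, the images $I_1,I_2$ of the groups $H^0_c(U_i,\mathcal F)$ in $H^0(\PP^1,\mathcal F)$ are orthogonal complements of each other. This gives Novikov additivity: $\sign(\mathcal F)=\sign(I_1)+\sign(I_2)$. The same holds for the twisted complex. As $A$ is trivial on $U_2$, both sides of our formula depend only on $\mathcal F$ near $\bar U_1$.

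So we may replace $\mathcal F$ on $U_2$ by the mirror image of $\mathcal F|U_1$. Then $\mathcal F$ is constructible for the strata $\{0\}$, $\C^*$, $\{\infty\}$.

The functors $j_!(\cdot\otimes A)$ and $\phi$ are exact and preserve duality on the complexes built from the simple constituents of $\mathcal F$. We may therefore pass to ${}^p\mathcal H^0\mathcal F$. By isotropic reduction we may then pass to an orthogonal sum of simple self-dual perverse sheaves. It remains to check the formula for these.

For a sheaf supported at $0$ both sides equal $-2\sign(\mathcal F)$. For one supported at $\infty$ both vanish.

Otherwise $\mathcal F$ is the intersection complex of an irreducible self-dual real local system $V$ on $\C^*$. Then $\phi\mathcal F=0$ and $H^0(\PP^1,\mathcal F)=0$. The twisted signature vanishes for reasons of symmetry, unless the form on $V$ is skew. In that case $V$ has rank two, and its monodromy is a rotation by $2\pi\alpha$ with $0<\alpha<1/2$.

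Let $\theta<\alpha$. Tensoring one eigenline of $V_\C$ with $A_\C$ gives two unitary rank one systems, on which the Hermitian form has the same sign. Their exponents in $(0,1)$ at $0,a,\infty$ are
\[
(\alpha+\theta,\,1-\theta,\,1-\alpha)\quad\text{and}\quad(\alpha-\theta,\,\theta,\,1-\alpha).
\]
The sums are $2$ and $1$. So one of the two one-dimensional groups $H^1$ has type $(1,0)$ and the other has type $(0,1)$ \cite[Sec.~2]{DM}. Their signatures cancel, and the same holds for the other eigenline.
\end{proof}

Now let $f:Z\to\PP^1$ be a nowhere locally constant holomorphic map from a complex manifold, and $M$ a polarized Hodge module with strict support $Z$. For rational $\theta$, regard $A$ as a variation of type $(0,0)$. Let $M_A$ be the module with strict support $Z$ whose generic variation is that of $M$ tensored with $f^*A$. Let $P_i$ be the modules of MH3 on $f^{-1}(0)$.

\begin{prop}\label{twist}
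Let $\beta\in H_*(Z)$. For all sufficiently small $a\ne0$, and then all sufficiently small rational $\theta>0$,
\[
\Bigl\langle\,\delta(M_A)-2\delta(M)+2\sum_j\delta(P_{2j}),\ \beta\Bigr\rangle=0 .
\]
\end{prop}

\begin{proof}
Shrink $Z$ to a relatively compact open set carrying $\beta$. For small $a$, the module $M$ has no vanishing cycles along $f=a$. For small $\theta$, the complex underlying $M_A$ is $j_!(K\otimes f^*A)=Rj_*(K\otimes f^*A)$. We prove the relation separately for $t$ and for $\ell$.

{\em The Hodge side.} Embed $Z$ in $Z\times\PP^1$ by the graph of $f$. Let $V_0,V_a$ be the $V$-filtrations along $H_0:=\{t=0\}$ and $H_a:=\{t=a\}$. The $D$-module of $M_A$ is $\mathcal M'u^\theta\oplus\mathcal M'u^{-\theta}$, where $\mathcal M'$ is the localization of $\mathcal M$ along $H_0+H_a$. The $V$-filtrations are discrete, so for small $\theta$
\[
V_0^0(\mathcal M'u^\theta)=(V_0^{-\theta}\mathcal M)u^\theta=(V_0^0\mathcal M)u^\theta,\qquad
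V_a^0(\mathcal M'u^\theta)=(V_a^{\theta}\mathcal M)u^\theta=(V_a^{>0}\mathcal M)u^\theta .
\]
For $u^{-\theta}$ the roles of $0$ and $a$ are exchanged. By MH5(a), these identifications respect the Hodge filtrations. The class of each graded piece of a logarithmic de Rham complex depends only on its terms, which are coherent sheaves. Hence, again by MH5(a),
\[
MHC_y(M_A)=MHC_y\bigl(M(*H_0)(!H_a)\bigr)+MHC_y\bigl(M(!H_0)(*H_a)\bigr).
\]
Now use MH4 at $0$ and at $a$. For $y=1$ the terms $\psi M$ and $\psi M(-1)$ cancel. Thus $t(M_A)=2t(M)-2t(\phi M)$.

{\em The topological side.} Choose a Whitney stratification of $Z$ adapted to $K$ and $f^{-1}(0)$, and satisfying Thom's condition $a_f$ \cite{Hi}. Write $L^*(TZ)\cap\beta$ as a rational combination of classes $g_*(L^*(TW)\cap[W])$, for finitely many test maps $g$. We may take these to be real analytic.

By Thom's condition there is a disc $\Delta$ around $0$ such that each $f\circ g$ is a stratified submersion over $\Delta\setminus\{0\}$. Let $a\in\Delta$. Then each $g$ is also a test map for $M_A$. For $W$ of even dimension, apply Lemma \ref{curve} to the self-dual shift of $R(f\circ g)_*g^*K$. By the projection formula and MH3, it says
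\[
\sigma\bigl(W;j_!(K\otimes f^*A)\bigr)=2\sigma(W;K)-2\sigma(W;\phi K).
\]
Lemma \ref{lef}(2), applied to both sides, finishes the proof.
\end{proof}

\section{Comparison of Hirzebruch classes and $L$-classes}

\begin{lem}\label{pull}
Let $\pi:Y\to X$ be a holomorphic $\PP^1$-bundle over a manifold of dimension $n\ge1$, and let $M$ have strict support $X$. Put $M_Y:=\pi^*M[1]$. Then
\[
\delta(M_Y)=-L^*(T_\pi)\cdot\pi^*\delta(M).
\]
\end{lem}

\begin{proof}
Filtering the de Rham complex by the degree along the base gives $MHC_1(M_Y)=-\lambda_1(T_\pi^*)\cdot\pi^*MHC_1(M)$. So $t(M_Y)=-\pi^*t(M)$.

A test map to $Y$ composed with $\pi$ is a test map to $X$. So $\ell(M_Y)=\pm\pi^*\ell(M)$, with a sign depending only on $n$ and $w$. Take one of the smooth modules with $t(M)\ne0$ from the proof of Proposition \ref{nonres}. That proposition applies to both $M$ and $M_Y$, so the sign is $-1$.
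\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We prove the following statement by induction on $c\ge0$, for all complex manifolds at once:
\begin{quote}
$(A_c)$\quad If the support of $M$ has codimension at least $e$, then $\delta(M)$ vanishes in degrees less than $2(e+c)$.
\end{quote}
Since $\delta(M)$ restricts to zero off the support, $(A_0)$ holds. Assume $(A_c)$. The defect has only even components, so we have to show that its component $\delta^c(M)$ of degree $2(e+c)$ vanishes. By MH1 and $(A_c)$ we may assume that $M$ has strict support of codimension $e$.

Let $h:X'\to X$ be a projective resolution of this support, and $M'$ the module with strict support $X'$ and the same generic variation. In Lemma \ref{lef}(1), the sum of the $P^{-2j}$ is $M$ plus modules with smaller support. By $(A_c)$ the latter do not contribute in degree $2(e+c)$. So
\begin{equation}\label{bir}
\delta^c(M)=h_*\delta^c(M').
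\end{equation}
We may therefore assume that $e=0$, and that $M$ comes from a variation $V$ on the complement of a normal crossing divisor $D=\{s=0\}$ with smooth components. If $\dim X=0$, Proposition \ref{nonres} applies. So let $\dim X\ge1$.

Let $\pi:Y\to X$ be the $\PP^1$-bundle obtained from the total space of $\OO(D)$ by adding a section $Y_\infty$ at infinity. With $z$ the tautological section, $f:=s/z$ is a meromorphic function on $Y$. For $a\ne0$, the section $Y_a:=\{z=s/a\}$ is disjoint from $Y_\infty$, and
\[
\operatorname{div}\frac f{f-a}=\operatorname{div}\frac s{s-az}=\pi^{-1}D+Y_\infty-Y_a .
\]
The support of this divisor has normal crossings, and all multiplicities are $\pm1$. So for small rational $\theta>0$, the variation $\pi^*V\otimes f^*A$ on its complement is {\em non-resonant}. By Proposition \ref{nonres}, the corresponding module $M_{Y,A}$ has
\begin{equation}\label{zero}
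\delta(M_{Y,A})=0 .
\end{equation}

Choose a sequence of blow-ups $p:Z\to Y$ with smooth centers such that $f$ becomes a holomorphic map $Z\to\PP^1$. Let $M_Z$ be the module with strict support $Z$ defined by $\pi^*V$. Given $\beta\in H_{2c}(Y)$, apply Proposition \ref{twist} to $M_Z$ and the Gysin pullback $p^!\beta\in H_{2c}(Z)$. The modules $P_{2j}$ are supported in codimension at least one. By $(A_c)$ they do not contribute in degree $2c$. So, for suitable $a$ and $\theta$,
\[
\langle\delta^c((M_Z)_A),p^!\beta\rangle=2\langle\delta^c(M_Z),p^!\beta\rangle .
\]
By (\ref{bir}), this reads
\[
\langle\delta^c(M_{Y,A}),\beta\rangle=2\langle\delta^c(M_Y),\beta\rangle .
\]
The left side vanishes by (\ref{zero}). As $\beta$ was arbitrary, $\delta^c(M_Y)=0$.

By Lemma \ref{pull} and $(A_c)$, we have $\delta^c(M_Y)=-\pi^*\delta^c(M)$. Since $\pi$ has a section, $\pi^*$ is injective. So $\delta^c(M)=0$, which proves $(A_{c+1})$.
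\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For smooth $X$ this is Theorem \ref{A} together with (\ref{Lsm}). In general, use induction on the dimension of the support. We may assume that $M$ has strict support. Choose $h:X'\to X$ and $M'$ as in the last proof. Then $L_*(M')=T_{1*}(M')$, since $X'$ is a compact manifold. Push this equality down by Lemma \ref{lef}(1). All summands other than $M$ have smaller support, so their two classes agree by induction. Hence $L_*(M)=T_{1*}(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The pairing attached to $IC_X^H$ is the Goresky--MacPherson pairing \cite{GM}, up to a sign depending only on $n$. By Theorem \ref{B}, $IT_{1*}(X)=\pm L_*(X)$ with such a sign. The case $X=\PP^n$ shows that it is $+1$. This also proves (2). Pushing down to a point gives (1), because $(-1)^nMHC_1(IC^H_X)=\sum_p[I\Omega^p_X]$.
\end{proof}

\begin{rem}
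No Hodge structure on the cohomology of $X$ enters the proof. The direct image theorem MH2 is applied only to resolutions, and to the projective families that fix the signs. This is why no K\"ahler assumption is needed.
\end{rem}

\end{document}
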